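# The Galois Alperin weight conjecture via the Fargues–Fontaine curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Navarro's Galois refinement of Alperin's weight conjecture for all finite groups and all primes, together with its extension to group automorphisms. In particular, the weight conjecture holds over every field of characteristic $p$. The proof counts branched covers of the Fargues–Fontaine curve and does not use the classification of finite simple groups. The recently announced numerical weight conjecture is used once, in the last step.

## 1. Introduction

Fix a prime $p$, and let characters take values in $\overline{\mathbb Q}_p$. For a finite group $G$, let $\operatorname{dz}(G)$ be the set of irreducible characters of defect zero. Let $\operatorname{Alp}(G)$ be the set of conjugacy classes of *weights* $(Q,\theta)$, where $Q\le G$ is a $p$-subgroup and $\theta\in\operatorname{dz}(N_G(Q)/Q)$.

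Alperin [Al] conjectured that $|\operatorname{IBr}(G)|=|\operatorname{Alp}(G)|$. Navarro [Na] proposed that every $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ has the same number of fixed points on the two sets.

**Previous results.**

* Turull [Tu2] proved Navarro's refinement for $p$-solvable groups. That case rests on the rationality of correspondences above the Glauberman correspondence. Turull established this rationality in [Tu1], and Ladisch [La] strengthened it to Morita equivalences over $\mathbb F_p$ and $\mathbb Q_p$.
* Feng, Fu and Zhou [FFZ] reduced the refinement to an inductive condition on simple groups. The condition is known for some families, including groups of Lie type in defining characteristic [FFZ] and the Suzuki and Ree groups [Zh].
* A September 2026 preprint of OpenAI [OA] proves the numerical blockwise conjecture. In particular it gives $|\operatorname{IBr}(G)|=|\operatorname{Alp}(G)|$ for all $G$. It makes no assertion about equivariance.

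**New results.**

**Theorem A.** *Let $G$ be a finite group. Every element of $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)\times\operatorname{Aut}(G)$ has the same number of fixed points on $\operatorname{IBr}(G)$ and on $\operatorname{Alp}(G)$.*

The Galois group acts on both sets through a cyclic quotient, so there is a Galois-equivariant bijection between them. Counting Galois orbits gives the following.

**Corollary.** *Let $k$ be any field of characteristic $p$. The number of simple $kG$-modules equals the number of conjugacy classes of pairs $(Q,V)$, where $Q$ is a $p$-subgroup and $V$ is a simple projective $k[N_G(Q)/Q]$-module.*

What we prove is the following statement, which does not depend on [OA].

**Theorem B.** *There is a subset of $\operatorname{Alp}(G)$, stable under $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)\times\operatorname{Aut}(G)$, on which every element has as many fixed points as on $\operatorname{IBr}(G)$.*

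By the equality in [OA], this subset is all of $\operatorname{Alp}(G)$, and Theorem A follows. We do not prove the blockwise form of Theorem A, nor the existence of a bijection equivariant for all of $\operatorname{Aut}(G)$.

**Method.** The absolute Galois group $\Gamma_E$ of a $p$-adic field $E$ is the fundamental group of the Fargues–Fontaine curve. We show that branched covers of this curve behave like branched covers of a closed surface. This produces numbers $c_\chi(E)$, for the $\Gamma_E$-fixed $\chi\in\operatorname{Irr}(G)$, such that
$$\frac{|\operatorname{Hom}(\Gamma_E,G)|}{|G|}=\sum_\chi c_\chi(E),\qquad c_\chi(E')=c_\chi(E)^{[E':E]}.$$
A homomorphism $\Gamma_E\to G$ either is tame or has image with a nontrivial normal $p$-subgroup. The tame ones count Frobenius-fixed Brauer characters. This leads to an equivariant weight formula in which $\operatorname{dz}(G)$ is replaced by the set of $\chi$ for which $c_\chi$ is a $p$-adic unit. We then show that these characters have defect zero.

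The chain sums are due to Knörr and Robinson [KR]. The idea of using many symmetric branch points with $p$-singular monodromy to force a normal $p$-subgroup comes from [OA], where it is carried out on genus one curves by a different argument. For $p$-groups, a character formula for $|\operatorname{Hom}(\Gamma_E,G)|$ is due to Yamagishi [Ya]; see also [BG].

## 2. Covers of the Fargues–Fontaine curve

### 2.1. Background

Fix a complete algebraically closed field $C_0\supset\overline{\mathbb F}_p$ with value group $\mathbb R_{>0}$. The letter $C$ always denotes a complete algebraically closed extension of $C_0$. Put $v=-\log|\cdot|$. Let $E/\mathbb Q_p$ be finite, with uniformizer $\pi$ and residue field $\mathbb F_q$.

Let $X=X_{C,E}=Y/\varphi^{\mathbb Z}$ be the adic Fargues–Fontaine curve. Normalize rank one points of $Y$ by $|[c]|=|c|$, and call $r=v(\pi)$ the *radius*. We choose the generator $\varphi$ so that it multiplies radii by $q$. We use the following facts.

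**(F1)** A classical point $x\in Y$ is the zero of an element $\xi_x=\pi-[a]$. Any primitive element of degree one vanishing at $x$ is a unit multiple of $\xi_x$ and may be used in its place. The residue field $C_x$ is algebraically closed, and $c\mapsto[c](x)$ maps $C$ onto it. The ring of a connected rational subdomain is a principal ideal domain, whose maximal ideals are its classical points. [FF; Ke; FS, II.1]

**(F2)** The rank one points of $Y$ form a tree. Its *skeleton* consists of the Gauss points $\eta_r$, $r>0$. The complement of the skeleton is the disjoint union of the *residue discs* $\{v(\xi_x)>r(x)\}$. We say that the Gauss point of $\{v(\xi_x)\ge r(x)+d\}$ has *depth* $d$. Lengths are measured by radius on the skeleton and by depth in the discs.

**(F3)** The curve $X$ is connected, $\pi_1(X)=\Gamma_E$, and $X\otimes_EE'=X_{C,E'}$. The sections of $\mathcal O(1)$ are parametrized by $u\in C$ with $|u|<1$, through $s_u=\sum_{j\in\mathbb Z}\pi^j[u^{q^{-j}}]$. [FF, 8.6; FS, II.2]

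**(F4)** For a perfectoid space $\mathsf S$ over $\overline{\mathbb F}_p$, the relative curve satisfies $Y_{\mathsf S}^\diamond=\mathsf S\times\operatorname{Spd}\breve E$. The $C$-points of $\operatorname{Div}^1=\operatorname{Spd}\breve E/\varphi^{\mathbb Z}$ are the classical points of $X$. Finite étale covers are unchanged on passing to diamonds, and they satisfy $v$-descent. [FS, II.1; Sc]

**(F5)** A filtered colimit of Banach rings along contractive maps has the same finite étale algebras as its completion. In particular, finite étale covers and their morphisms spread out from a quasicompact fibre to a neighbourhood. [KL, 2.6.8; Sc, 11.23]

**(F6)** Over a complete algebraically closed nonarchimedean field of characteristic zero, every finite étale analytic cover of a smooth algebraic curve is algebraic (Gabber, Lütkebohmert). [Lü; Ra]

A *basic domain* is a set $U=\{\rho_1\le|z|\le\rho_2\}$ with $\rho_1<\rho_2$. Here either $z=\pi$, or $z=\xi_x/[c]$ and $U$ lies in the residue disc of $x$. In the second case $\rho_1=0$ is allowed.

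By (F1), each maximal ideal of $\mathcal O(U)$ is generated by some $z-[a]$. Finite sums $\sum[c_j]z^j$ are dense in $\mathcal O(U)$. Such a sum has norm $\max|c_j|\rho^j$ on $|z|=\rho$, as one sees by evaluating it at a point with general residue.

A *perforated domain* $W$ is obtained from $U$ by removing finitely many disjoint small open discs $\{|z-[a_l]|<\theta\}$. Subtracting polar terms one at a time and using the norm formula shows that each $f\in\mathcal O(W)$ is a uniform limit of finite sums
$$\sum_j[c_j]z^j+\sum_l\sum_{j<0}[c_{lj}](z-[a_l])^j \tag{1}$$
in which every term has norm at most $\|f\|$.

### 2.2. Bounded bases

**Lemma 2.1.** *Fix $m$, $\rho_1$, $\rho_2$ and a positive lower bound for $|p|$ on $U$. There is a constant $\Lambda$ with the following property. Every generically étale free $\mathcal O(U)$-algebra $B$ of rank $m$ has a basis of elements of sup-norm at most $1$ such that:*

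* *every $b\in B$ has coordinates of norm at most $\Lambda\|b\|$;*
* *the discriminant has absolute value at least $\Lambda^{-1}$ at the boundary Gauss points of $U$.*

*Proof.* At a boundary Gauss point $\eta$, the algebra $B\otimes\mathcal H(\eta)$ has a basis that is orthogonal up to a factor $2$ for the spectral norm. By weak approximation and clearing denominators, one family $b_1,\dots,b_m\in B$ serves at both boundary points. Replace the spectral norms by norms $|\cdot|_1,|\cdot|_2$, within a factor $2$, for which this family is orthogonal. For a disc there is only one norm.

Suppose the $b_i$ span a proper submodule of $B$. We construct an orthogonal family with larger span. After multiplying the $b_i$ by Teichmüller elements, we have $\sum_{i\in J}b_i\in(z-[a])B$ for some nonempty $J$ and some point $z=[a]$ of $U$.

If $U$ is a disc, replace a term of largest norm by this sum divided by $z-[a]$.

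Otherwise rescale $z$ so that $a=1$. Suppose $z^jb_i$ is at most $b_{i'}$ in both norms, for some $j$ and distinct $i,i'\in J$. Then replace $b_{i'}$ by $b_{i'}+z^jb_i$ and delete $i$ from $J$. This preserves orthogonality and the divisibility. Repeat as long as possible. If only one vector remains in $J$, divide it by $z-1$.

In the remaining case $k=|J|>1$, we have $|z|_1<1<|z|_2$, and the vectors $z^jb_i$ ($i\in J$, $j\in\mathbb Z$) are pairwise incomparable. List them as $(w_s)_{s\in\mathbb Z}$, with $|w_s|_2$ strictly increasing, $|w_s|_1$ strictly decreasing, and $w_{s+k}=zw_s$. Put
$$v_s=\frac{w_s+\dots+w_{s+k-1}}{z-1}\in B.$$
Then $v_{s+1}-v_s=w_s$ and $v_{k+1}=zv_1$. So replacing $(b_i)_{i\in J}$ by $v_1,\dots,v_k$ enlarges the span. For either norm, the leading terms of $v_1,\dots,v_k$ involve distinct $b_i$, so the new family is orthogonal.

The colength is finite, so we eventually obtain an orthogonal basis of $B$. Multiplying by monomials $[c]z^j$, we make its boundary norms lie between a positive constant and $1$. This bounds coordinates at the boundary, and hence on $U$.

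For the discriminant, let $b_i^*$ be the trace-dual basis at $\eta$. Choose a field factor $L$ of $B\otimes\mathcal H(\eta)$ on which $|b_i^*|$ is largest. Let $w$ equal $1/b_i^*$ on $L$ and $0$ on the other factors. The $i$-th coordinate of $w$ is $\operatorname{Tr}(b_i^*w)=[L:\mathcal H(\eta)]$, which has absolute value at least $|m!|$. Hence $\|b_i^*\|=\|w\|^{-1}$ is bounded. So is the inverse discriminant $\det\operatorname{Tr}(b_i^*b_j^*)$. ∎

### 2.3. Limits

Fix an ultrafilter on an index set. Write $\prod$ for bounded families modulo null families. Consider perforated domains $W_i$ over fields $C_i$, with fixed $\rho_1,\rho_2,\theta$ and with $r$ confined to a compact interval. There are two settings.

* **(I)** The coordinate is $z=\pi$ or $z=\xi_{x_i}$. The limiting inequalities define a domain $W_\infty$ in the curve over $C_\infty=\prod C_i$.
* **(II)** The coordinate is $z=\xi_{x_i}/[c_i]$ with $\lim|c_i|=0$. The limiting inequalities define a domain $W_\infty$ in the affine line over $\Omega=\prod C_{x_i}$. Teichmüller coefficients are evaluated at $x_i$.

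In both settings a family of classical points $y_i\in W_i$ has a limit point with residue field $\prod C_{y_i}$, and every classical point of $W_\infty$ arises in this way. In (II), this holds because the valuation rings of $C_{y_i}$ and $C_{x_i}$ agree modulo a Teichmüller element tending to zero.

Consequently, taking limits of the coefficients in (1) commutes with evaluation and preserves sup-norms. If $W'$ lies in the interior of $W$, the terms of (1) decay uniformly on $W'$. We obtain ring homomorphisms
$$\mathcal O(W_\infty)\to\prod\mathcal O(W_i)\to\mathcal O(W'_\infty)\to\prod\mathcal O(W'_i),$$
and the composite of any two consecutive maps is restriction.

By the first map and (F5), a finite étale cover of $W_\infty$ has a *lift* to $W_i$ for almost all $i$. A morphism between two lifts is given by an idempotent, and so is bounded. By the second map, it comes over $W'$ from a unique morphism of the original covers.

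**Lemma 2.2.** *Let $T_i\to U_i$ be finite flat generically étale covers of degree $m$, whose discriminants have boundedly many zeros. There is a finite flat cover $T_\infty$ of the interior of $U_\infty$, étale outside the limits of these zeros, whose lift over any perforated domain avoiding those limits is $(T_i)$.*

*Proof.* Use the bases of Lemma 2.1. The structure constants are bounded, and their limits define $T_\infty$. Write the discriminants as $u_i\prod_l(z-[a_{il}])$ with units $u_i$. Both $u_i$ and $u_i^{-1}$ are bounded at the boundary, and hence on $U_i$. Therefore $\lim u_i$ is a unit. The last assertion follows from (F5). ∎

A cover is *Kummer* at $x$ if it is a disjoint union of covers obtained by adjoining a root of $\xi_x$.

**Lemma 2.3.** *There is a constant $M\ge1$, depending only on $E$ and $m$, with the following property. Let $x$ have radius $r$, and let $r\le\alpha<\beta\le\infty$. Every étale cover of degree at most $m$ of $\{\alpha<v(\xi_x)<\beta\}$ is Kummer on $\{\alpha+Mr\le v(\xi_x)\le\beta-Mr\}$.*

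*In particular, an étale cover of degree at most $m$ of the disc $\{v(\xi_x)>\alpha\}$ is trivial on $\{v(\xi_x)\ge\alpha+Mr\}$.*

*Proof.* Using $\varphi$, assume $r\in[1,q]$. Suppose a sequence of covers fails to be Kummer on annuli $\{1/2\le|z|\le2\}$ whose distance from both ends tends to infinity. In setting (II), Lemma 2.2 gives a limiting finite étale cover of $\mathbb G_{m,\Omega}$. It is Kummer by (F6), and hence so is its lift. This is a contradiction.

So for large $M$, the stated annulus is covered by a chain of overlapping annuli on each of which the cover is Kummer. After adjoining $\xi_x^{1/m!}$ these annuli and their overlaps remain connected, and the cover becomes trivial. For large $M$ the $m!$-th roots of unity exist on the disc, by Hensel's lemma. Hence the cover is Kummer. ∎

Let $S$ be a finite set of classical points of $X$. By Lemma 2.3, every finite étale cover of $X\setminus S$ is Kummer near $S$. It therefore extends to a finite flat cover of $X$. If the degree is $m$, the discriminant has at most $m|S|$ zeros.

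**Proposition 2.4.** *Let $S_i\subset X_{C_i}$ have $n$ points, with limit set $S_\infty\subset X_{C_\infty}$.*

1. *A family of covers of $X_{C_i}\setminus S_i$ of bounded degree has a limit cover of $X_{C_\infty}\setminus S_\infty$. The limit is unaffected by changes inside discs shrinking to $S_i$.*
2. *If $|S_\infty|=n$, taking limits is an equivalence between such families, modulo the ultrafilter, and covers of $X_{C_\infty}\setminus S_\infty$. It preserves local monodromy.*

*Proof.* Cover $X$ by the interiors of finitely many annuli. Apply Lemma 2.2 on each, and glue by the correspondence of morphisms. This gives (1).

In (2), the points of $S_i$ stay apart. By Lemma 2.3, all the covers are Kummer on discs of one fixed size around these points. Kummer covers and their morphisms extend uniquely from an annulus to the punctured disc. So lifting over perforated domains and filling in these discs is inverse to taking limits. ∎

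Call $\Sigma_i\subset S_i$ a *cluster* if, in a coordinate of type (II), its points have distinct finite limits and the other points of $S_i$ tend to infinity. If $|S_\infty|<n$, rescaling at a closest pair produces a cluster with at least two points. Let $S_i'$ be obtained from $S_i$ by keeping only one point of the cluster.

**Proposition 2.5.** *For almost all $i$, a cover of $X\setminus S_i$ of degree at most $m$ is equivalent to the following data:*

* *a cover of $X\setminus S_i'$;*
* *a topological cover of a closed disc with $|\Sigma_i|$ punctures;*
* *an identification of the local monodromy of the first with the boundary monodromy of the second.*

*Proof.* By Lemma 2.3 the cover is Kummer on a long annulus separating the cluster from the other points. Cut along this annulus. The outer part extends uniquely to a cover of $X\setminus S_i'$. By the proof of Proposition 2.4, now in setting (II), the inner parts correspond to finite étale covers of $\mathbb A^1_\Omega$ minus the limit points. Apply (F6) and the complex Riemann existence theorem. ∎

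These equivalences respect fibre products and constant covers, so they also apply to torsors.

### 2.4. Hurwitz spaces

Let $G$ be a finite étale group scheme over $E$, that is, a finite group with an action of $\Gamma_E$. Let $\operatorname{Conf}_n\subset(\operatorname{Div}^1)^n\times\operatorname{Spd}C_0$ be the complement of the diagonals.

**Theorem 2.6.** *The set $\mathcal H(C,S)$ of isomorphism classes of $G$-torsors on $X_C\setminus S$ is finite, and is unchanged by extension of $C$. These sets are the geometric fibres of a finite étale map $\mathcal H\to\operatorname{Conf}_n$.*

*For constant $G$, the sets $\operatorname{Hom}(\pi_1(X_C\setminus S,t),G)$ are likewise the fibres of a finite étale map $\mathcal F\to\operatorname{Conf}_{n+1}$.*

*Proof.* Fix $S$ and omit it from the notation.

*Base change is injective.* Any extension $C'$ embeds over $C$ in an ultrapower of $C$, by model completeness of algebraically closed valued fields. Base change to an ultrapower is the diagonal map of Proposition 2.4(2). Hence $\mathcal H(C)\to\mathcal H(C')$ is injective.

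*Base change is independent of the embedding.* Let $T\in\mathcal H(C')$. A point of the Berkovich spectrum of $C'\widehat\otimes_CC'$ gives two pullbacks of $T$. By Proposition 2.4(2), the locus where they are isomorphic is closed under ultralimits, and so is its complement. The spectrum is connected because $C$ is algebraically closed [Sc, 14.6]. The locus contains the diagonal point. So the pullbacks of $T$ along any two $C$-embeddings into a common field are isomorphic.

*Finiteness.* Suppose $T_1,T_2,\dots\in\mathcal H(C)$ are distinct, and let $T$ be their limit over a nonprincipal ultrapower $C'$. There are two embeddings of $C'$ in its own ultrapower: the diagonal, and the ultrapower of $C\to C'$. They pull $T$ back to the limits of the families $(T)_i$ and $((T_i)_{C'})_i$. Hence $T\cong(T_i)_{C'}$ for almost all $i$, contradicting injectivity.

So $\mathcal H(C)$ is finite. It is then unchanged by ultrapowers, and therefore by all extensions.

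*Families.* Let $\mathsf S\to\operatorname{Conf}_n$ be strictly totally disconnected. A *family* is a finite flat cover of $X_{\mathsf S}$ with $G$-action that is a torsor away from the sections and Kummer on discs around them.

Let $s$ be a component of $\mathsf S$. Apply (F5) outside small discs, and fill in the discs with Kummer covers. This extends each of the finitely many torsors at $s$ to a family near $s$. Isomorphisms at $s$ extend in the same way.

On a sufficiently small neighbourhood of $s$, these families represent each torsor exactly once at every geometric point. Otherwise an ultralimit of exceptional points tending to $s$ would contradict Proposition 2.4(2) and invariance under field extension. So the sheaf of isomorphism classes of families is locally constant and finite. By (F4) it is finite étale.

Locally on the base, $\mathcal F$ is the disjoint union of the covers $T/\operatorname{Aut}(T)$ evaluated at the extra point $t$. ∎

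By construction, local monodromy is locally constant on $\mathcal H$. For constant $G$, so is the conjugacy class of the monodromy group: apply the theorem to the subgroups of $G$.

## 3. A character formula

Let $G$ be a finite étale group scheme over $E$. The group $\Gamma_E$ acts on $\operatorname{Irr}(G)$ by $(\gamma\chi)(g)=\gamma(\chi(\gamma^{-1}g))$. Identify a class function $w$ with the central element $\sum w(g)g$. Write $e_\chi$ and $\omega_\chi$ for the idempotent and the central character of $\chi$.

Fix a finite Galois extension $E^*/E$ that splits $G$, and a primitive $|G|$-th root of unity in $E^*$. A *marking* of a point of $X$ is a lift to $X\otimes E^*$. At a marked point, the local monodromy of a $G$-torsor is a conjugacy class of $G$. For distinct marked points $x_1,\dots,x_n$, put
$$Z_E(w_1,\dots,w_n)=\sum_T\frac1{|\operatorname{Aut}T|}\prod_jw_j(g_j).$$
Here $T$ runs over the $G$-torsors on $X\setminus\{x_1,\dots,x_n\}$, and $g_j$ is the local monodromy at $x_j$. Define $c_\chi(E)=Z_E(e_\chi)$.

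**Proposition 3.1.** *The number $Z_E$ does not depend on $C$ or on the marked points, and*
$$Z_E(w_1,\dots,w_n)=\sum_\chi c_\chi(E)\,\omega_\chi(w_1\cdots w_n).$$
*Moreover $Z_E(1)=|Z^1(\Gamma_E,G)|/|G|$, and $c_\chi(E)=0$ unless $\chi$ is fixed by $\Gamma_E$.*

*Proof.* Move one marked point at a time through $X\otimes E^*$ minus a finite set. This space is connected, so Theorem 2.6 gives independence.

Now let $x_2$ approach $x_1$. By Proposition 2.5, a torsor then amounts to a torsor with $x_2$ omitted, together with a factorization $g=g_1g_2$ of its monodromy at $x_1$. Hence $Z_E(w_1,w_2,\dots)=Z_E(w_1w_2,\dots)$. This gives the formula. The value $Z_E(1)$ follows from (F3).

Changing one marking replaces $e_\chi$ at that point by $e_{\gamma\chi}$, for an arbitrary $\gamma\in\Gamma_E$. So $c_\chi(E)=Z_E(e_\chi,e_\chi)=Z_E(e_{\gamma\chi}e_\chi)$, which vanishes if $\gamma\chi\ne\chi$. ∎

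**Proposition 3.2.** *If $\chi$ is fixed by $\Gamma_E$ and $[E':E]=m$, then $c_\chi(E')=c_\chi(E)^m$.*

*Proof.* Put $n_\chi=|G|/\chi(1)$. Let $X'$ be an étale cover of $X\setminus S$ of degree $m$, with $S\neq\emptyset$. Let $b=\sum_y(e_y-1)$, summed over the punctures $y$ of $X'$ with ramification indices $e_y$. Define
$$\kappa(X')=n_\chi^{-b}\sum_T\frac1{|\operatorname{Aut}T|}\prod_ye_\chi(g_y),$$
where $T$ runs over the $G$-torsors on $X'$. Markings do not matter here, because $\chi$ is fixed.

*Replacing a cluster by one point preserves $\kappa$.* In Proposition 2.5, let $\Sigma$ be the compact surface lying over the disc, with its punctures filled in. Consider torsors on the punctured surface, framed on the $l$ boundary circles, with boundary monodromies $h_1,\dots,h_l$. By the Frobenius–Mednykh formula, their number weighted by $\prod e_\chi(g_y)$ is
$$n_\chi^{-\operatorname{Eul}(\Sigma)}\prod_j\chi(h_j^{-1}).$$
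The replacement turns $\Sigma$ into $l$ discs. By Riemann–Hurwitz, the resulting power of $n_\chi$ is exactly compensated by the change in $b$.

Given a family $X'_i$ with boundedly many branch points, remove clusters until none remains, and apply Proposition 2.4. We conclude that
$$\kappa(X_i')=\kappa(\lim X_i')\quad\text{for almost all }i.\tag{2}$$

Choose monic separable polynomials $P_0,P_1\in E[y]$ of degree $m$, with $E[y]/(P_0)\cong E^m$ and $E[y]/(P_1)\cong E'$. Fix $u_1\in C_0$ with $0<|u_1|<1$. Put $f_u=s_u/s_{u_1}$, and consider
$$X'_u:\quad(1-f_u)P_0(y)+f_uP_1(y)=0.$$
Its discriminant is $\delta(f_u)$ for a polynomial $\delta$ over $E$ with $\delta(0)\delta(1)\ne0$. By (F3), $\delta(f_u)$ vanishes identically only when $f_u$ is a root of $\delta$ in $E$. Remove these finitely many classical parameters $u$ from the Berkovich open unit disc over $C_0$. What remains is connected.

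For each remaining parameter, take $S_u$ to consist of the zeros of $s_{u_1}$ and of $\delta(f_u)$. These sets have bounded size. Both $S_u$ and $X'_u$ commute with ultralimits in $u$, because the defining equations converge. By (2), $\kappa(X'_u)$ is locally constant, and hence constant. It equals $c_\chi(E)^m$ at $u=0$ and $c_\chi(E')$ at $u=u_1$. ∎

The number $|G|^2c_\chi(E)$ is an algebraic integer for every $E$. By Proposition 3.2, all powers of $c_\chi(E)$ have denominator dividing $|G|^2$. So $c_\chi(E)$ is integral.

For an abstract finite group $G$, choose $E$ containing the $|G|$-th roots of unity and define
$$\mathcal D(G)=\{\chi\in\operatorname{Irr}(G):c_\chi(E)\text{ is a }p\text{-adic unit}\}.$$
By Proposition 3.2 this set is independent of $E$. It is stable under automorphisms of $G$. It is also stable under $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$, because $c_{\sigma\chi}=\sigma(c_\chi)$.

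Suppose $G$ carries a $\Gamma_E$-action fixing $\chi$. Passing to a splitting field shows that $c_\chi(E)$ is still a unit exactly when $\chi\in\mathcal D(G)$. Hence
$$c_\chi(E')\longrightarrow\begin{cases}1&\chi\in\mathcal D(G),\\0&\text{otherwise}\end{cases}\tag{3}$$
$p$-adically as $k\to\infty$, uniformly over extensions $E'/E$ of degree divisible by $k!$.

**Lemma 3.3.** *If $O_p(G)\ne1$, then $\mathcal D(G)=\emptyset$.*

*Proof.* Let $V\ne1$ be an abelian normal $p$-subgroup. Each nonempty fibre of $\operatorname{Hom}(\Gamma_{E'},G)\to\operatorname{Hom}(\Gamma_{E'},G/V)$ has size $|Z^1(\Gamma_{E'},V)|$, for the corresponding action on $V$. This is a power of $p$, and it is at least $|V|^{[E':\mathbb Q_p]}$ by Tate's local Euler characteristic formula. So $Z_{E'}(1)\to0$. By (3), the limit is also $|\mathcal D(G)|$. ∎

## 4. Wild branch points

Let $G$ be a constant group of order divisible by $p$. Fix a field $E_0$ containing the $|G|$-th roots of unity, with absolute ramification index $e\ge3$. Let $N$ be a power of $p$, and let $E/E_0$ be unramified of degree $N$.

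In this section $Y$, $\pi$, $q$ and $\varphi$ refer to $E_0$. Thus $X=X_{C,E}=Y/\varphi^{N\mathbb Z}$. The constant $M$ of Lemma 2.3 for degree $|G|$ is independent of $N$.

Call $b_1,\dots,b_n$ *generic* over $C_0$ if the absolute value on $C_0[b_1,\dots,b_n]$ is a Gauss norm. Let $C$ be the completed algebraic closure of $C_0(a_0,\dots,a_{N-1})$, where the $a_k$ are generic with $v(a_k)=1$. Choose a $C_0$-point $x'$ of radius in $(1,q)$. Let $S\subset X$ consist of the $2N$ points
$$x_k=\varphi^k\{\pi=[a_k]\},\qquad x'_k=\varphi^kx'\qquad(k\in\mathbb Z/N).$$

**Theorem 4.1.** *Let $\mathcal B$ be the set of $G$-torsors on $X\setminus S$ whose monodromy group $H$ satisfies $O_p(H)=1$ and whose local monodromy at every $x_k$ is a nontrivial $p$-element.*

*If $N$ is large, $\mathcal B$ has a partition into sets of size divisible by $p$. On each part, the conjugacy class of $H$ is constant, and so are the multisets of local monodromy classes at the $x_k$ and at the $x_k'$.*

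### 4.1. Reduction to a symmetric torsor

**Lemma 4.2.** *Let $b_1,\dots,b_n$ be generic, and let $\Pi$ be the product of the residue discs of the points $\pi=[b_j]$. Let a finite étale cover be defined over $C_0$ near the corresponding point of $(Y^\diamond)^n$. Then its monodromy group over $\Pi$ is a $p$-group.*

*Proof.* Adjoining $\pi^{1/p^\infty}$ in each factor turns $\Pi$ into the perfected polydisc $\widetilde\Pi=\{|T_j-b_j|<|b_j|\}$. The Galois closure of this extension is pro-$p$, because $\mu_p\subset E_0$. So it suffices to treat $\widetilde\Pi$.

The cover of $\widetilde\Pi$ is pulled back from the completed perfected Gauss field $F$ of $C_0(T_1,\dots,T_n)$. On any smaller closed polydisc, each $f\in F^\times$ has the form $f(b)(1+h)$ with $\|h\|<1$. By Hensel's lemma, every tame extension of $F$ splits there. So the monodromy comes from wild inertia. ∎

Let $\Pi$ be the product of the residue discs of the $x_k$, and keep the $x_k'$ fixed. Call a torsor *mobile* if its component in $\mathcal H|_\Pi$ has degree one. By Lemma 4.2, the other components have degree divisible by $p$. They supply the parts of the partition for the torsors that are not mobile.

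Choose an isometric $C_0$-automorphism $\tau$ of $C$ with $\tau(a_k)=a_{k+1}$. Then $\varphi\tau$ permutes the $x_k$ cyclically, and likewise the $x'_k$. It fixes the $|G|$-th roots of unity, and it permutes the mobile members of $\mathcal B$.

Choose $j\equiv1\pmod N$ such that $(\varphi\tau)^j=\varphi\tau^j$ has $p$-power order on this finite set. Its nontrivial orbits supply further parts. It remains to show that it has no fixed point.

Suppose, then, that $T\in\mathcal B$ is mobile and fixed. Let $H$ be its monodromy group, and put
$$A=N_G(H)/C_G(H),\qquad\bar H=H/Z(H)\trianglelefteq A.$$
Let $Y^\circ\subset Y$ be the preimage of $X\setminus S$, and let $\bar T\to Y^\circ$ be the $\bar H$-torsor given by $T$. Its monodromy group $H_\infty$ is normal in $\bar H$, with cyclic quotient. Put $K=C_A(H_\infty)$.

We record three facts. The first two use $O_p(\bar H)=1$, which holds because $Z(H)$ is a $p'$-group.

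**(a)** *The local monodromy at $x_0$ is a $p$-element of $H_\infty$ outside $K$.* Indeed, $Z(H)$ and $Z(H_\infty)$ are $p'$-groups.

**(b)** *Every $p$-subgroup $Q\le A$ normalized by $H_\infty$ lies in $K$.* Put $Q_1=[Q,H_\infty]\le Q\cap\bar H$. Then $[Q_1,H_\infty]\le Q_1\cap H_\infty\le O_p(H_\infty)=1$. So $Q_1\le C_{\bar H}(H_\infty)$. This centralizer is central-by-cyclic, hence abelian, and it is normal in $\bar H$. It is therefore a $p'$-group, and $Q_1=1$.

**(c)** *Over any interval of radii $[q^i,q^{i+|G|}]$, the monodromy group of $\bar T$ is $H_\infty$.* By the symmetry of $T$, the number of its components over $[q^i,q^{i+l}]$ is independent of $i$. This number is nonincreasing in $l$, so it takes the same value at $l$ and $l+1$ for some $l\le|G|$. Then consecutive intervals of length $l$ have the same components as their union. Hence they have the same components as all of $Y^\circ$.

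We shall construct a $p$-subgroup contradicting (b).

### 4.2. Moving one branch point

Let $\xi=\pi-[a_0]$, let $D=\{v(\xi)>1\}$ be the residue disc of $x_0$, and put $D_s=\{v(\xi)\ge1+s\}$ for $s>0$. Define $d=v(\xi)-1$ on $D$. Extend $d$ periodically under $\varphi^N$, and by zero elsewhere.

Since $T$ is mobile, it extends to a section of $\mathcal H$ as $x_0$ moves through $D$. Over this section, take the part of $\mathcal F$ consisting of homomorphisms with image $H$. This is an $A$-torsor $\mathcal T$ on the space of pairs $(t,x)\in Y^\diamond\times D^\diamond$, where $x$ is the moving branch point and $t$ avoids the branch points. Its restriction to $x=x_0$ contains $\bar T$.

Let $y\in\bar T$ be a geometric point over $t\in Y^\circ$. After extending $C$, the point $t$ becomes classical, and $\{t\}\times D_s$ is a disc in the curve over the larger field. For $s>d(t)$, let $\Gamma_y(s)\le A$ be the monodromy group of $\mathcal T$ over this disc, based at $y$. For a subgroup $Q\le A$, put
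$$\psi_Q(y)=\inf\{s\ge1+d(t):\Gamma_y(s)\le Q\}.$$
Lemma 2.3, applied in the variable $x$, gives
$$1+d\le\psi_Q\le M+d.\tag{4}$$
Let $F_{Q,k}(t)$ be the sum of the $k$ largest values of $\psi_Q$ on the geometric fibre of $\bar T$ over $t$. This function is $\varphi^N$-periodic, because $\mathcal T$ depends only on the image of $t$ in $X$.

Call a function on $Y^\circ$ *subharmonic* if it has the following property. Take the tree spanned by the skeleton and the punctures, and add finitely many segments. Then the function is convex on every edge, and at every vertex the sum of its outgoing slopes is nonnegative.

This property is local. It is preserved by sums, maxima and uniform limits. Factorization into the $\xi_x$ shows that it holds for $\log|g|$ whenever $g$ is analytic.

**Lemma 4.3.** *The functions $\psi_Q$ are continuous, and the functions $F_{Q,k}$ are subharmonic.*

*Proof.* Work over a perforated domain $W\subset Y^\circ$ on which $d<s_0\le1+d$ for a constant $s_0$. Let $\operatorname{Spa}R$ be the tilt of the perfectoid space obtained from $\bar T|_W$ by adjoining $\pi^{1/p^\infty}$.

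By (F4), $\mathcal T/Q$ pulls back to a finite étale cover of the relative disc $D_{s_0}\subset Y_R$. This cover has a tautological section over $\xi=0$, which extends uniquely to the $\xi$-adic completion. We have $\Gamma_y(s)\le Q$ exactly when this section extends to $D_s$ in the fibre at $y$.

Choose finitely many module generators of the cover, each of norm at most $1$. Let $\beta$ be the value of one of them on the formal section. We claim that there is an expansion
$$\beta=\sum_{j\ge0}w_j\xi^j,\qquad w_j\in W_{\mathcal O_{E_0}}(R^\circ)[1/[a_0]],$$
with the following property. Let $[c_j]$ be the leading Teichmüller coefficient of $w_j$. At each point of $\operatorname{Spa}R$, either all coefficients of $w_j$ have absolute value at most $1$, or $w_j$ is $[c_j]$ times an integral unit.

To prove this we use a division argument of Kedlaya and Liu [KL, §3.3]. Modulo $\xi$, replace $w=[c]+\pi w'$ by $[c]+[a_0]w'$. At a given point, let $\|\cdot\|$ denote the supremum of the absolute values of the coefficients. If $|c|>|a_0|\|w'\|$, the result is a Teichmüller element times a unit, and remains so under further replacements. Otherwise $\|w\|$ drops by at least the factor $|a_0|$. So finitely many replacements suffice at all points at once. Constructing the $w_j$ successively proves the claim.

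If the section extends to $D_s$ at $y$, then every $\beta$ has norm at most $1$ on that disc. Induction on $j$ and the maximum principle give $\log|c_j(y)|\le j(1+s)$ for all $j$. Conversely, these inequalities make the series converge on $D_{s'}$ for every $s'>s$. Therefore
$$\psi_Q=\max\Bigl(1+d,\ \sup_{\beta,\ j\ge1}\bigl(\tfrac1j\log|c_j|-1\bigr)\Bigr).\tag{5}$$

Formula (5) shows that $\psi_Q$ is lower semicontinuous. It is upper semicontinuous because sections over closed discs spread out, by (F5). By Dini's theorem, the finite partial suprema in (5) converge uniformly.

We have $|c_j|=|c_j^\sharp|$, and $c_j^\sharp$ can be approximated by functions on finite étale covers of $\bar T|_W$. So $\psi_Q$ is a uniform limit of functions of the form $\frac1n\max_j\log|f_j|$ on such covers.

For a function of this form, consider the sum of its $l$ largest values in a fibre. It equals $\frac1n\log$ of the largest absolute value of a product $f_{j_1}(y_1)\cdots f_{j_l}(y_l)$ with distinct $y_i$. These products are the roots of a monic polynomial with coefficients $g_i\in\mathcal O(W)$. The sum is therefore $\max_i\frac1{ni}\log|g_i|$, which is subharmonic. Take $l$ to be $k$ times the degree of the auxiliary cover, divide by that degree, and pass to the limit. ∎

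Put $F=F_{Q,k}$. A bounded convex function on a ray is nonincreasing. So by (4), the slope of $F$ towards $x_0$ is at most $k$. Its slope towards a puncture outside the $\varphi^N$-orbit of $x_0$ is at most $0$. Those other punctures may therefore be ignored in the subharmonicity inequalities.

In particular, $F$ is convex on the skeleton intervals $[q^{-N},1]$ and $[1,q^N]$. On each it has equal values at the endpoints. So both outgoing skeleton slopes at $\eta_1$ are at most $0$. Their sum is at least $-k$, so each is at least $-k$. It follows that
$$F(\eta_1)-k\le F(\eta_r)\le F(\eta_1)\qquad(q^{-N}\le r\le1).\tag{6}$$

Since $\bar H$ normalizes $K$, the function $\psi_K$ is constant on fibres. We identify it with $F_{K,1}$.

**Lemma 4.4.** *We have $\psi_K(\eta_1)\ge e$.*

*Proof.* Suppose not. The function $\psi_K-d$ is nonincreasing along the ray to $x_0$. Take a circle $\Sigma=\{v(\xi)=1+d_0\}$ with $d_0>\max(M,e)$. By subharmonicity, there is $s<d_0+e$ such that $\psi_K<s$ throughout $\Sigma$.

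By the proof of Lemma 4.3, the tautological section then extends to a morphism of finite étale covers
$$\bar T|_\Sigma\times D_s\longrightarrow\mathcal T/K\quad\text{over }\Sigma\times D_s.$$
The image of a component has constant degree. By (a), this degree is divisible by $p$ at $x=x_0$.

Now take $x\in D_s$ with $\xi_x=\xi-[b]$ and $v(b)=1+s$. By Lemma 2.3, on $\Sigma$ the source is Kummer in $\xi$ and the target is Kummer in $\xi_x$. Kummer theory shows that $\xi^j\xi_x$ is a $p$-th power on $\Sigma$ for some $j$.

Normalize $z=\xi/[c]$ so that $|z|=1$ on $\Sigma$. Then $z^{j+1}-[b/c]z^j$ is a $p$-th power in $\mathcal O(\Sigma)^\circ$, and $v(b/c)=s-d_0<e=v(p)$. Since $v(\xi)>v(p)$ on $\Sigma$, the norm formula gives
$$\mathcal O(\Sigma)^\circ/p=(\mathcal O_{C_{x_0}}/p)[z^{\pm1}].$$
A $p$-th power in this ring cannot have two consecutive nonzero coefficients. This is a contradiction. ∎

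By (6) and Lemma 4.4, we have $\psi_K(\eta_r)\ge e-1\ge2$ for $q^{-N}\le r\le1$.

### 4.3. End of the proof of Theorem 4.1

Fix $\epsilon>0$. By (6) and convexity, each $F_{Q,k}$ has total variation at most $2k$ on $[q^{-N},1]$. The number of these functions is bounded in terms of $G$. So, if $N$ is large in terms of $G$ and $\epsilon$, there is an interval
$$[q^{i-1},q^{i+|G|+1}]\subset(q^{-N},1)$$
on which all of them vary by at most $\epsilon$. Put $J=[q^i,q^{i+|G|}]$.

For $r\in J$, the two outgoing skeleton slopes of $F_{Q,k}$ at $\eta_r$ have sum at most $3\epsilon/r$. Along any path from $\eta_r$ into a residue disc, the slope therefore lies between $-3\epsilon/r$ and $0$.

Let $\mathcal R$ be obtained from the annulus of radii $J$ by removing the open discs of depth $Mr$ around the punctures and all open discs of depth $2Mr$. Each $F_{Q,k}$ varies by at most $(1+6M)\epsilon$ on $\mathcal R$.

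The $k$-th largest value of $\psi_Q$ in a fibre is $F_{Q,k}-F_{Q,k-1}$. So all values of all the $\psi_Q$ over $\mathcal R$ lie in boundedly many intervals of length $2(1+6M)\epsilon$. Choose $\epsilon$ small enough, depending only on $G$ and $M$, that some $s\in(1,2)$ avoids these intervals.

Then $\Gamma_y(s)\le Q$ if and only if $\psi_Q(y)<s$. By continuity this condition is open and closed over $\mathcal R$. Hence $\Gamma_y(s)$ is locally constant on $\bar T|_{\mathcal R}$, and so is normalized by the monodromy group over $\mathcal R$.

By Lemma 2.3, the cover is trivial or Kummer on each removed disc. So removing these discs does not change the monodromy group, which is $H_\infty$ by (c).

Take $y$ over $\eta_r$ with $r\in J$, and put $Q=\Gamma_y(s)$. Represent $\eta_r$ by a point $\pi=[b]$ with $b$ generic over $C$. Lemma 4.2, applied to $\mathcal F$ and $(a_0,\dots,a_{N-1},b)$, shows that $Q$ is a $p$-group. It is normalized by $H_\infty$. It is not contained in $K$, because $\psi_K(\eta_r)\ge2>s$. This contradicts (b). ∎

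## 5. Proof of Theorem B

A *chain* $\mathbf c$ of length $|\mathbf c|=n\ge0$ is a sequence $1<P_1<\dots<P_n$ of $p$-subgroups of $G$. Let $G_{\mathbf c}$ be its stabilizer. For $H\le G\rtimes\operatorname{Aut}(G)$, put
$$\mu(H)=\sum_{\mathbf c\text{ fixed by }H}(-1)^{|\mathbf c|}.$$

If $H$ has a nontrivial normal $p$-subgroup $P$ contained in $G$, then $\mu(H)=0$. Indeed, the relations $Q\le QP\ge P$ contract the poset of nontrivial $H$-stable $p$-subgroups of $G$.

For $H\le G$, the number $\mu(H)$ is divisible by $|C_G(H)|_p$. Indeed, $g\mapsto\mu(\langle H,g\rangle)$ is a virtual character of a Sylow $p$-subgroup of $C_G(H)$, and it vanishes at every $g\ne1$.

**Lemma 5.1.** *Let $\varepsilon$ be a central idempotent of $\mathbb Z_pG$. The number of $\chi\in\mathcal D(G)\setminus\operatorname{dz}(G)$ with $\omega_\chi(\varepsilon)=1$ is divisible by $p$.*

*Proof.* We may assume that $p$ divides $|G|$. Congruences are modulo the maximal ideal of $\overline{\mathbb Z}_p$.

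Let $\mathbf u$ be the sum of the nontrivial $p$-elements of $G$. If $\chi$ has defect zero, then $\omega_\chi(\mathbf u)=0$. If its block has defect group $P\ne1$, then $\omega_\chi(\mathbf u)\equiv-1$. This is because $\operatorname{Br}_P(1+\mathbf u)$ is a multiple of the sum of the elements of $Z(P)$, and hence nilpotent.

Choose $E_0$ as in Section 4. By (3), we may also assume $c_\chi(E_0)\equiv1$ on $\mathcal D(G)$. Take $N$ and $E$ as in Theorem 4.1. Put the weight $\mathbf u$ at each $x_k$ and the weight $\varepsilon$ at each $x'_k$, and restrict these class functions to subgroups.

A $G_{\mathbf c}$-torsor is a $G$-torsor together with a monodromy-fixed point in the orbit of $\mathbf c$. Hence
$$\sum_{\mathbf c/G}(-1)^{|\mathbf c|}Z_E^{G_{\mathbf c}}(\mathbf u,\dots,\mathbf u,\varepsilon,\dots,\varepsilon)=\sum_T\frac{\mu(H_T)}{|C_G(H_T)|}\prod_k\mathbf u(g_k)\,\varepsilon(g_k'),$$
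where $H_T$ is the monodromy group of $T$.

On the right, every term is $p$-integral, and only $T\in\mathcal B$ contribute. By Theorem 4.1 the sum is divisible by $p$.

On the left, the terms with $|\mathbf c|>0$ are congruent to $0$, by Proposition 3.1 and Lemma 3.3. The remaining term is $\sum_\chi c_\chi(E)\,\omega_\chi(\mathbf u)^N\omega_\chi(\varepsilon)$. It is congruent to $(-1)^N$ times the number in the statement. ∎

**Proposition 5.2.** *For every finite group $G$ we have $\mathcal D(G)\subseteq\operatorname{dz}(G)$.*

*Proof.* Put $h=|\mathcal D(G)\setminus\operatorname{dz}(G)|$, and suppose $h>0$. Let $\varepsilon\in\mathbb Z_pG$ be the sum of the block idempotents of positive defect.

The element $\varepsilon^{\otimes n}$ is a central idempotent for $G\wr S_n$. Let $h_n$ be the number of $\chi\in\mathcal D(G\wr S_n)$ with $\omega_\chi(\varepsilon^{\otimes n})=1$. For $n\ge1$ these characters lie over characters of $G^n$ of positive defect, so they have positive defect. Lemma 5.1 gives $p\mid h_n$ for $n\ge1$.

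Consider a $G\wr S_n$-torsor branched at one point, with local monodromy in $G^n$. By (F3), it consists of an étale $E$-algebra of degree $n$ and a $G$-torsor on the corresponding punctured cover of $X$. The exponential formula and Proposition 3.1 give
$$\sum_nZ_E^{G\wr S_n}(\varepsilon^{\otimes n})\lambda^n=\exp\sum_{E'/E}\frac{Z^G_{E'}(\varepsilon)}{|\operatorname{Aut}(E'/E)|}\lambda^{[E':E]},$$
summed over isomorphism classes of finite extensions. For $\sum_nZ_E^{S_n}(1)\lambda^n$, the same formula holds with numerator $1$.

Work modulo $\lambda^{h+1}$. Start with a field containing enough roots of unity, and replace it by extensions $E$ of degree $k!$. By (3), $Z^G_{E'}(\varepsilon)\to h$ uniformly in $E'\supseteq E$. The denominators in the exponent are bounded, so in the limit
$$\sum_nh_n\lambda^n\equiv\Bigl(\sum_n|\mathcal D(S_n)|\lambda^n\Bigr)^h=(1+\lambda+\cdots)^h\pmod{\lambda^{h+1}}.$$
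Write $h=p^ah'$ with $p\nmid h'$. The coefficient of $\lambda^{p^a}$ on the right is congruent to $h'$ modulo $p$. This contradicts $p\mid h_{p^a}$. ∎

*Proof of Theorem B.* Let $\gamma=(\sigma,\alpha)$. Choose a power $q>1$ of $p$ such that $\sigma$ raises $|G|_{p'}$-th roots of unity to the $q$-th power. Choose $E$ with residue field $\mathbb F_q$ that contains the $|G|_p$-th roots of unity. Let $\Gamma_E$ act on $G$ through its unramified quotient, with Frobenius acting as $\alpha$.

Frobenius then acts as $\gamma$ on Brauer characters and on characters of defect zero. By Proposition 5.2, it also acts as $\gamma$ on $\mathcal D(G)$.

Let $E_k/E$ be totally ramified of degree $k!$. View cocycles as homomorphisms $\rho:\Gamma_{E_k}\to G\rtimes\langle\alpha\rangle$. We compute
$$\frac1{|G|}\sum_\rho\mu(\operatorname{im}\rho)\tag{7}$$
in two ways.

First, interchange the sums over $\rho$ and over chains. This gives $\sum(-1)^{|\mathbf c|}Z_{E_k}^{G_{\mathbf c}}(1)$, summed over the $\alpha$-stable $G$-orbits of chains. Here Frobenius acts on $G_{\mathbf c}$ through an element $g\alpha$ fixing $\mathbf c$. By (3) and Lemma 3.3, this sum tends to $|\mathcal D(G)^\gamma|$.

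Second, only tame $\rho$ contribute to (7). Indeed, the image of wild inertia is a normal $p$-subgroup of $\operatorname{im}\rho$ contained in $G$. A tame cocycle is a pair $(a,b)\in G^2$ with $a\alpha(b)a^{-1}=b^q$, and this equation forces $b$ to be $p$-regular.

So the number of tame cocycles, divided by $|G|$, is the number of $p$-regular classes $\mathcal K$ with $\alpha(\mathcal K)=\mathcal K^q$. By Brauer's permutation lemma, it equals $|\operatorname{IBr}(G)^\gamma|$. The same holds for each $G_{\mathbf c}$. Hence (7) is independent of $k$, and
$$|\mathcal D(G)^\gamma|=\sum_{\mathbf c}(-1)^{|\mathbf c|}\,|\operatorname{IBr}(G_{\mathbf c})^\gamma|.\tag{8}$$
The sum is again over stable orbits, with $\alpha$ adjusted by an inner automorphism to fix $\mathbf c$.

Chains with first term $Q$ correspond to chains of $N_G(Q)/Q$ of length one less. For these, $\operatorname{IBr}(G_{\mathbf c})=\operatorname{IBr}(G_{\mathbf c}/Q)$. Applying (8) to each $N_G(Q)/Q$ gives
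$$|\operatorname{IBr}(G)^\gamma|=\sum_Q|\mathcal D(N_G(Q)/Q)^\gamma|,$$
where $Q$ runs over the $\alpha$-stable classes of $p$-subgroups, including $Q=1$.

By Proposition 5.2, the classes of pairs $(Q,\theta)$ with $\theta\in\mathcal D(N_G(Q)/Q)$ form a subset of $\operatorname{Alp}(G)$. This subset is stable and has the required fixed-point counts. This proves Theorem B, and with it Theorem A. ∎
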